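\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.95in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Asymptotic stability of the global vortex]{Asymptotic stability of the global vortex\\ for relativistic Ginzburg--Landau equations in 2D}
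\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the degree-one vortex of the relativistic Ginzburg--Landau equation in $2+1$ dimensions, allowing any potential that is uniformly convex in $|\Phi|^2$. The linearization consists of a massless field and a massive field. For the quartic potential the latter has infinitely many internal modes. We prove that all small equivariant finite-energy perturbations converge to the vortex in local energy, up to a phase, provided a Fermi golden rule holds at the second harmonic of each internal mode and of the threshold. We verify the hypotheses for generic small deformations of the quartic potential. For the quartic potential itself, the golden rule remains an assumption.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The problem}
The relativistic Ginzburg--Landau equation
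\begin{equation}\label{GL}
\p_t^2\Phi-\Delta\Phi+(|\Phi|^2-1)\Phi=0,\qquad \Phi:\R\times\R^2\to\mathbb C,
\end{equation}
is the planar, complex analogue of the $\phi^4$ model. It is the case $G(s)=\frac12(s-1)^2$ of
\begin{equation}\label{eq}
\p_t^2\Phi-\Delta\Phi+G'(|\Phi|^2)\Phi=0,\qquad G\in C^\infty([0,\infty)),\quad G'(1)=0,\quad \inf G''>0 .
\end{equation}
All solutions below are equivariant: $\Phi=e^{i\vartheta}u(t,r)$ in polar coordinates, with $u$ complex-valued. Put
\[
f(u)=G'(u^2)u,\qquad m=f'(1)^{1/2},\qquad \Delta_1=\p_r^2+r^{-1}\p_r-r^{-2}.
\]
The problem $\Delta_1U=f(U)$, $U(0)=0$, $U(\infty)=1$ has a unique nonnegative solution, and this solution is strictly increasing \cite{CEQ,INSZ}. The static field $\Phi_0=e^{i\vartheta}U(r)$ is the \emph{global vortex}.

Its energy is infinite, so we use the relative energy, factored as in \cite{LM}. With $z=u/U$ and $\mu=rU^2$, this is
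\begin{gather}\label{energy}
E=\int_0^\infty\mu e\,dr,\qquad e=\tfrac12(|z_t|^2+|z_r|^2)+F,\\
F=\frac{G(U^2|z|^2)-G(U^2)-G'(U^2)U^2(|z|^2-1)}{2U^2}\gtrsim U^2(|z|^2-1)^2.\notag
\end{gather}
It is conserved and vanishes exactly at the vortices $e^{i\theta_0}\Phi_0$. It is small whenever $(\Phi-\Phi_0,\p_t\Phi)$ is small in $H^1\times L^2$.

The linearization at $U$ splits into two equations; see \cite{PP}.
\begin{itemize}
\item[-] The imaginary part is a massless field, with zero-energy resonance $U$.
\item[-] The real part, multiplied by $\sqrt r$, solves $w_{tt}+Hw=0$, where
\begin{equation}\label{H}
H=-\p_r^2+\frac{3}{4r^2}+f'(U)=-\p_r^2+m^2+V,\qquad V=-\frac{\nu}{r^2}+O(r^{-4})\quad(r\to\infty).
\end{equation}
The essential spectrum of $H$ is $[m^2,\infty)$. For \eqref{GL} one has $m^2=2$ and $\nu=9/4>1/4$, so $H$ has infinitely many eigenvalues (internal modes) accumulating at $m^2$.
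\end{itemize}
Thus the linearized flow has infinitely many localized periodic solutions. The question is whether the nonlinear flow nevertheless returns to the vortex.

\subsection{Internal modes and some literature}
Weinstein and Xin \cite{WX} proved equivariant asymptotic stability of the vortex for the heat flow. Gravejat, Pacherie and Smets \cite{GPS} proved orbital stability for the Schr\"odinger flow. For \eqref{GL}, the closest work is that of Palacios and Pusateri \cite{PP}. They proved decay for the linearized equivariant flow on the continuous spectrum, and left open both nonlinear asymptotic stability and the validity of a golden rule.

The damping of internal modes through the Fermi golden rule goes back to Sigal \cite{Si} and Soffer--Weinstein \cite{SW}. For Klein--Gordon equations with finitely many modes see \cite{BC,LLY,LP}, and for the $\phi^4$ kink see \cite{KMM}. Recently L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{LPPSS} proved asymptotic stability, with rates, of the self-dual \emph{magnetic} vortex under equivariant perturbations in weighted Sobolev spaces. They check the golden rule by rigorous numerics. In that model all dynamical fields are massive and there is a single gap eigenvalue. These results do not cover \eqref{GL}, and we know of no earlier nonlinear asymptotic stability theorem for the global vortex under the relativistic flow.

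\subsection{Main result}
Let $\psi(r,\tau)$ be the solution of $H\psi=\tau^2\psi$ with $\psi\sim r^{3/2}$ as $r\to0$. Let $\chi$ be a smooth even cutoff, with $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
\[
\Omega=\{m\}\cup\{\omega\in(0,m):\ \omega^2\text{ is an eigenvalue of }H\},\qquad a(r)=\frac{f''(U(r))}{2\sqrt r}.
\]

\begin{assumption}\label{A}
\textup{(a)} $\inf\operatorname{spec}H>m^2/4$.

\textup{(b)} For every $\omega\in\Omega$,
\begin{equation}\label{FGR}
\Gamma(\omega):=\lim_{R\to\infty}\int_0^\infty\chi(r/R)\,a(r)\,\psi(r,\omega)^2\,\psi(r,2\omega)\,dr\ne0 .
\end{equation}
\end{assumption}

The limit exists by Lemma \ref{jost}.

\begin{theorem}\label{main}
Under Assumption \ref{A} there is $\eps_0>0$ with the following property. Every equivariant solution of \eqref{eq} with $E\le\eps_0^2$ is global. With $e^{i\theta(t)}=u(t,1)/|u(t,1)|$, it satisfies, for every $R>0$,
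\begin{equation}\label{conv}
\lim_{t\to\pm\infty}\Big(\|\Phi(t)-e^{i\theta(t)}\Phi_0\|_{H^1(|x|<R)}+\|\p_t\Phi(t)\|_{L^2(|x|<R)}+\big\||\Phi(t)|-U\big\|_{L^\infty(\R^2)}\Big)=0 .
\end{equation}
\end{theorem}

The second theorem concerns the hypotheses. Let $U,f$ be those of \eqref{GL}, and let $\mathcal X$ be the Fr\'echet space of real smooth functions supported in $[1,2]$. For $\eta\in\mathcal X$ and small $s$, define $f_s$ on $(0,1)$ by
\begin{equation}\label{fs}
f_s(U+s\eta)=\Delta_1(U+s\eta).
\end{equation}
Then $f_s=f$ outside $[U(1),U(2)]$, and we extend it by $f$. This gives an equation of the form \eqref{eq} with infinitely many internal modes, and $f_s\to f$ in $C^\infty$ as $s\to0$.

\begin{theorem}\label{generic}
Assumption \ref{A}\textup{(a)} holds for \eqref{GL}. For every $\eta$ in a residual subset of $\mathcal X$, and all but countably many small $s$, the nonlinearity $f_s$ satisfies both parts of Assumption \ref{A}. For these equations \eqref{conv} holds with no spectral hypothesis.
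\end{theorem}

\begin{remark}[What is not proved]
We do not prove \eqref{FGR} for \eqref{GL} itself, so for that equation Theorem \ref{main} is conditional. By Lemma \ref{jost}, the single condition $\Gamma(m)\ne0$ implies all but finitely many of the others. The non-rigorous computations in \cite{BJQU} give nonzero second-harmonic radiation for the first two modes, which have $\omega^2/m^2\approx0.8133$ and $0.9979$.
\end{remark}

\begin{remark}[About the hypotheses]
Only the self-interaction of each mode appears in \eqref{FGR}. No non-resonance relation between different modes is imposed. The data need no decay or regularity beyond finite energy. In return, we obtain no rate, and we do not claim that $\theta(t)$ converges.
\end{remark}

\subsection{Strategy of the proof}
We classify the limits of time translates of the solution. This is the Liouville scheme of Martel and Merle \cite{MM}; the use of solutions without radiation is in the spirit of \cite{DKM}. Call a solution \emph{small} if $E\le\eps^2$ with $\eps$ sufficiently small, and \emph{non-radiative} if
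\begin{equation}\label{NR}
\lim_{R\to\infty}\frac1{R^2}\int_{-R}^R\int_0^R r|z_r|^2\mu\,dr\,dt=0 .
\end{equation}
This property is invariant under time translations. Write
\[
\cD(t_0,R)=\frac1{R^2}\int_{t_0}^{t_0+R}\int_0^R r|z_r|^2\mu\,dr\,dt .
\]

\begin{proposition}\label{P1}
Every small solution satisfies $\limsup_{t\to\infty}\cD(t,R)\lesssim R^{-1/4}$ for all large $R$.
\end{proposition}

\begin{proposition}\label{P2}
After multiplication by a constant phase, a small non-radiative solution $u$ is real, and positive for $r\ge1$.
\end{proposition}

\begin{proposition}\label{P3}
Under Assumption \ref{A}, a small non-radiative solution which is real, and positive for $r\geq 1$, equals $U$.
\end{proposition}

The first two propositions need no spectral assumption. They are proved in Sections \ref{secprop} and \ref{secphase}. For the third we never expand in eigenfunctions. Section \ref{secamp} shows that the oscillating part of a non-radiative solution decays rapidly in $r$, with bounds \emph{proportional to a weighted supremum $\delta$ of the solution}. In Section \ref{secrig} we divide by $\delta$ and pass to a nonzero linear solution, whose lowest frequency violates \eqref{FGR}. Theorem \ref{generic} is proved in Section \ref{secgen}.

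\subsection{Proof of Theorem \ref{main}}
Global existence and the identities used here are in Subsection \ref{setup}. By time reversal it suffices to consider $t_n\to+\infty$. Put $z_n=z(t_n+\cdot)$ and $u_n=Uz_n$. The $u_n$ are uniformly bounded. Along a subsequence they converge locally uniformly in $\{r>0\}$, with weak convergence of the derivatives, to a small solution. By Proposition \ref{P1} and lower semicontinuity, the limit is non-radiative. Propositions \ref{P2} and \ref{P3} show that $z_n\to z_*$, a constant of modulus one.

By dominated convergence, $\mu|z_n-z_*|^2$ and $\mu F$ tend to zero in $L^1_{\rm loc}(\R\times[0,\infty))$. Multiplying \eqref{zeq} by $\mu(\bar z_n-\bar z_*)$ shows that $\mu(|\p_tz_n|^2-|\p_rz_n|^2)\to0$ against smooth compactly supported functions on $\R\times[0,\infty)$. Now test the second law in \eqref{laws} with $r\chi(r/R)\chi(t/R)$. For fixed large $R$,
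\[
\limsup_n\iint\chi(t/R)\chi(r/R)\mu e[z_n]\lesssim\limsup_n\iint_{|t|,r\le2R}\frac rR\,\mu|\p_rz_n||\nabla_{t,r}z_n|\lesssim R^{7/8},
\]
by Cauchy--Schwarz and Proposition \ref{P1}. The energy in $r<R/2$ at time $t_n$ is at most the energy in $r<R$ at time $t_n+t$ if $|t|\le R/2$. Its upper limit is therefore $O(R^{-1/8})$. Letting $R\to\infty$, we find that $\int_0^{R_0}\mu e\,dr\to0$ as $t\to\infty$, for every $R_0$.

Finally, for $r\le1$ we have
\[
r^2|z(r)-z(1)|^2+\int_0^1|z-z(1)|^2r'\,dr'\lesssim\int_0^1|z_r|^2\mu\,dr'
\]
by Cauchy--Schwarz and Hardy's inequality. Together with the one-dimensional Sobolev inequality and \eqref{basic}, this gives \eqref{conv}. \qed

\subsection{Notations}
We write $\lr r=(1+r^2)^{1/2}$, and $b\in S^s$ if $|\p_r^jb|\lesssim_j r^{s-j}$ for $r\ge1$ and all $j$. The function $\zeta=\mathbf 1_{r>0}(1-\chi)$ vanishes for $r\le1$ and equals $1$ for $r\ge2$. Frequency cutoffs in $r\in\R$ are
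\[
P_{\le\lambda}=\chi(-i\p_r/\lambda),\qquad P_{>\lambda}=1-P_{\le\lambda},\qquad P_\lambda=P_{\le2\lambda}-P_{\le\lambda}.
\]
The corresponding cutoffs in $t$ are $\Pi_{\le\lambda},\Pi_{>\lambda},\Pi_\lambda$. An exponent $L$ may be taken arbitrarily large. Implicit constants are uniform over small solutions.

\section{Linear Theory}

\subsection{The profile and the Jost solutions}
The function $U$ is smooth and odd, with $U'(0)>0$. Moreover
\begin{equation}\label{Uinf}
1-U-(mr)^{-2}\in S^{-4}.
\end{equation}
Indeed, $Y=1-U$ solves $-\Delta Y+cY=U/r^2$ with $c(r)\to m^2$. The maximum principle and interior estimates give $\p^jY=O(r^{-2})$. Rewrite the equation as $(m^2-\Delta)Y=r^{-2}-r^{-2}Y+O(Y^2)$ and convolve with the exponentially decaying Green function. If $\p^jY=O(r^{-2-\min(j,l)})$ for all $j$, the same follows with $l+2$ in place of $l$. This proves \eqref{Uinf}. In particular $V\in S^{-2}$ and $a\in S^{-1/2}$.

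For real $\tau$ let $k(\tau)=\sqrt{\tau^2-m^2}$, taken in $[0,\infty)\cup i(0,\infty)$.

\begin{lemma}\label{jost}
For $|\tau|>m$ the equation $H\psi=\tau^2\psi$ has solutions $\psi_\pm=e^{\pm ikr}b_\pm(r,\tau)$, where $b_\pm-1\in S^{-1}$ depends smoothly on $\tau$. For $|\tau|<m$ it has a solution $\psi_+$ of the same form. The function $\psi(\cdot,m)$ lies in some class $S^s$. Under Assumption \ref{A}\textup{(a)} the limits \eqref{FGR} exist, and $\Gamma$ is continuous on $\Omega$.
\end{lemma}

\begin{proof}
Solve $b''\pm2ikb'=Vb$ by a formal series with $j$th term in $S^{-j}$, take a Borel sum, and remove the rapidly decaying error by the Volterra equation. This gives $\psi_\pm$.

Let $\omega\in\Omega$, $\kappa=|k(\omega)|$, and $|V|\le C_0^2r^{-2}$. On $1\le r\le2C_0/\kappa$ we have $|\psi''|\lesssim r^{-2}|\psi|$, so $|\psi|+r|\psi'|\lesssim r^s$ for a fixed $s$. If $\kappa>0$, then beyond this interval $\kappa^2+V\ge\kappa^2/4$, and the maximum principle gives $|\psi|\lesssim\kappa^{-s}e^{-\kappa r/2}$. By the equation, $\{\psi(\cdot,\omega):\omega\in\Omega\}$ is bounded in $S^s$. Since $k(2\omega)$ is real and bounded below, repeated integration by parts shows that \eqref{FGR} converges uniformly on $\Omega$.
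\end{proof}

\subsection{A sideways estimate}

\begin{lemma}\label{side}
Let $w$ be continuous on $\R\times(0,\infty)$ and bounded on $\R\times I$ for each compact $I$. Suppose $w_{rr}-w_{tt}=(\frac3{4r^2}+b(t,r))w$ with $|b|\le C_0$. Then, for $0<r\le R$,
\[
\sup_t|w(t,r)|\le C(R,C_0)\,r^{-1/2}\sup_{\R\times[R,2R]}|w| .
\]
\end{lemma}

\begin{proof}
With $d=R-r$, d'Alembert's formula gives
\begin{equation}\label{diamond}
w(t,r)=w(t+d,R)+w(t-d,R)-w(t,R+d)+\frac12\iint_{|t'-t|+|r'-R|\le d}(w_{rr}-w_{tt}).
\end{equation}
So $n(r)=\sup_t|w(t,r)|$ obeys $n(r)\le C\sup_{[R,2R]}n+\int_r^R(s-r)(\frac3{4s^2}+C_0)n(s)\,ds$. Compare with the solution of $y''=(\frac3{4r^2}+C_0)y$, $y(R)=1$, $y'(R)=0$, which is $O(r^{-1/2})$.
\end{proof}

\subsection{Kernel bounds}
Let $\Lambda=\sqrt{m^2-\p_r^2}$ on $\R$. Let $\phi_\kappa$ be supported in $[\kappa/2,8\kappa]$, with $|\phi_\kappa^{(j)}|\lesssim\kappa^{-j}$. Choose $v_\kappa=c\min(\kappa,1)$ so that $\Lambda'(\xi)\ge v_\kappa$ on this interval. For $t>0$ the kernel $K(t,y)=\int e^{i(t\Lambda(\xi)+y\xi)}\phi_\kappa(\xi)\,d\xi$ satisfies
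\begin{equation}\label{KG}
\begin{gathered}
\|K(t)\|_{L^2}\lesssim\kappa^{1/2},\qquad \|K(t)\|_{L^\infty}\lesssim\lr\kappa^{3/2}t^{-1/2},\\
|K(t,y)|\lesssim\kappa\lr{\kappa(y+v_\kappa t)}^{-L}\quad\text{if }y\ge-v_\kappa t/2.
\end{gathered}
\end{equation}
These follow from Plancherel's theorem, van der Corput's lemma and integration by parts, respectively.

Let $\cK(F_1,F_2)(r)=\iint\mathsf k(y_1,y_2)F_1(r-y_1)F_2(r-y_2)\,dy$ be the symmetric bilinear operator with symbol $1/\mathfrak d$, where
\[
\mathfrak d(\xi_1,\xi_2)=m^2\big(4(\xi_1^2+\xi_1\xi_2+\xi_2^2)+3m^2\big).
\]
A \emph{weight} is a positive function with $g(r+y)\le C\lr y^Cg(r)$. Set
\[
\|F\|_{s,p,g}=\|gP_{\le1}F\|_{L^p}+\sup_{\kappa\ge1}\kappa^s\|gP_\kappa F\|_{L^p}.
\]
These weighted Besov norms have the usual properties. The operators $\p_r$ and $\Lambda^{-1}$ shift $s$ by one. Multiplication by a function whose derivatives of all orders are $O(g_0)$ changes $g$ to $g/g_0$. By Bernstein's inequality, $\|F\|_{5/12,\infty,g}\lesssim\|F\|_{11/12,2,g}$.

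\begin{lemma}\label{bil}
If $i+j\le1$, $p,p_1,p_2\in[1,\infty]$ and $1/p=1/p_1+1/p_2$, then
\[
\|\cK(\p_r^iF_1,\p_r^jF_2)\|_{11/12,p,g_1g_2}\lesssim\|g_1F_1\|_{L^{p_1}}\|g_2F_2\|_{L^{p_2}} .
\]
\end{lemma}

\begin{proof}
Up to a linear change of variables, $\mathsf k$ is a multiple of the Green function of $1-\Delta$ in $\R^2$. It decays exponentially, has a logarithmic singularity, and satisfies $|\nabla^l\mathsf k|\lesssim|y|^{-l}e^{-c|y|}$ for $l\ge1$. Hence $\mathsf k_*=\p_1^i\p_2^j\mathsf k$ lies in $L^1(\lr y^Ldy)$, and $\mathsf k_*(\cdot-(h,h))-\mathsf k_*$ has norm $O(|h|^{11/12}\lr h^L)$ there. The kernel of $P_\kappa$ has mean zero, so applying $P_\kappa$ produces a bilinear kernel of norm $O(\kappa^{-11/12})$. Conclude by the inequalities of Minkowski and H\"older.
\end{proof}

\section{Set-up and propagation estimate}\label{secprop}

\subsection{Conservation laws}\label{setup}
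The equation for $z$ is
\begin{equation}\label{zeq}
z_{tt}-\mu^{-1}(\mu z_r)_r+\big(G'(|u|^2)-G'(U^2)\big)z=0 .
\end{equation}
With $p=-\re(\bar z_tz_r)$ and $\ell=\frac12(|z_t|^2-|z_r|^2)-F$,
\begin{equation}\label{laws}
\p_t(\mu e)+\p_r(\mu p)=0,\qquad \p_t(\mu p)+\p_r(\mu|z_r|^2+\mu\ell)=\mu'\ell-\mu F_r ,
\end{equation}
where $F_r$ is the derivative at fixed $z$. If $E\le\eps^2$, the Sobolev and Cauchy--Schwarz inequalities give
\begin{equation}\label{basic}
\big||z|-1\big|\lesssim\eps r^{-1/2}\quad(r\ge1),\qquad |z(t,r)-z(t,1)|\lesssim\eps/r\quad(r\le1).
\end{equation}
So $u$ is bounded, $F\approx U^2(|z|^2-1)^2$, and $|F_r|\lesssim|U'|F/U$.

Equivariant $H^1_{\rm loc}$ functions are locally bounded. The standard local theory and finite speed of propagation therefore apply, and the bound on $u$ makes small solutions global. The identities in this section are justified by approximation with smooth solutions.

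Let $\p_\pm=\p_r\pm\p_t$. The first law in \eqref{laws} bounds the flux along each light ray $t\mp r=\text{const}$:
\begin{equation}\label{flux}
\int_{\rm ray}\mu\big(|\p_\pm z|^2+F\big)\,dr\lesssim\eps^2 .
\end{equation}
For $r\ge1$ write $z=\rho e^{i\theta}$ with $\theta$ continuous, and set $\gamma=|u|^2-1$ and $h=\mu\rho^2=r(1+\gamma)\approx r$. The charge $q(t,r)=\int_0^r\mu\im(\bar zz_t)\,dr'$ satisfies
\begin{equation}\label{q}
q_r=h\theta_t,\quad q_t=h\theta_r\quad(r\geq1),\qquad |q|\lesssim\eps r,\qquad\int_0^\infty\frac{q^2}{r^3}\,dr\lesssim\eps^2 .
\end{equation}
The last bound is Hardy's inequality.

\subsection{An almost monotone momentum}
We use a Morawetz multiplier \cite{Mo} with a moving cutoff, as in the propagation estimates of \cite{Gr,LS}. The phase is not controlled in $L^2$, so we correct the momentum by means of $q$. For a small constant $\eta>0$ put
\[
B=\frac{r^2}{r^2+R^2},\qquad \cP(t,R)=\int B\mu p\,dr+\frac12\int\zeta\Big(\frac Br+(2\eta-1)B_r\Big)q\theta_r\,dr .
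\]
By \eqref{q}, $\cP$ is uniformly bounded. It changes sign under time reversal.

\begin{lemma}\label{mono}
There are $\eta,c_0>0$ such that, for $0<c\le c_0$, $t_0\in\R$ and $T\ge R\ge2$,
\[
\cP(t_0+T,R+cT)-\cP(t_0,R)\ge c_0\cD(t_0,R)-Cc-Cc^{-1}R^{-1/2}.
\]
\end{lemma}

\begin{proof}
Translate time so that the moving radius is $R(t)=ct$, and write $R$ for $R(t)$ until the last paragraph. Let $x=r/R$, $v=r/t$, $X=\p_r+v\p_t$, and $A=-c(\arctan x-\frac x{1+x^2})=O(c)$. Then
\[
A_r=B_t=-vB_r,\qquad A_t=v^2B_r=2c^2B^2/r,\qquad B_r=2B(1-B)/r .
\]
Put $\beta_s=B/r+s(1-v^2)B_r$. For $|s|\le1$, the function $r\beta_s$ is a polynomial in $B$ without constant term. So $|\beta_s|\lesssim r(r+R)^{-2}$ and $|\nabla_{t,r}\beta_s|\lesssim(r+R)^{-2}$. From \eqref{laws}, $e=|z_t|^2-\ell$ and $B|U'|/U\lesssim R^{-2}$, we get
\begin{align}
\frac d{dt}\int\mu(Ae+Bp)&=\int\mu\big(B_r|Xz|^2+\beta_1\ell\big)+O(R^{-2})\notag\\
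&\ge\eta\int\mu B_r|Xz|^2+\int\zeta\big((1-\eta)hB_r(X\theta)^2+\beta_1\mu\ell\big)-CR^{-2}.\label{vir}
\end{align}
Below, all terms with a derivative on $\zeta$ are $O(R^{-2})$.

\emph{The amplitude.} Write $\mu\ell=\mu\ell_\rho+\frac12h(\theta_t^2-\theta_r^2)$, where $\ell_\rho=\frac12(\rho_t^2-\rho_r^2)-F$. With $\sigma=\rho-1$, equation \eqref{zeq} gives
\[
\p_t(\mu\sigma\sigma_t)-\p_r(\mu\sigma\sigma_r)=2\mu\ell_\rho+O(|\sigma|\mu e).
\]
By \eqref{basic}, $\int\zeta\beta_1\mu\ell_\rho$ is the time derivative of an $O(R^{-1})$ quantity, plus $O(R^{-3/2})$.

\emph{The phase.} By \eqref{q},
\[
(X\theta)^2=h^{-2}(Xq)^2-(1-v^2)(\theta_t^2-\theta_r^2),\qquad h(\theta_t^2-\theta_r^2)=\p_r(q\theta_t)-\p_t(q\theta_r).
\]
With $\beta=\beta_{2\eta-1}$, the phase terms in the second integral of \eqref{vir} are therefore
\[
-\frac12\frac d{dt}\int\zeta\beta q\theta_r+\int\frac\zeta h\Big((1-\eta)B_r(Xq)^2+\frac14(\beta_t\p_t-\beta_r\p_r)q^2\Big)+O(R^{-2}).
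\]
Use $(Xq)^2\ge\frac1{2r}X(q^2)-\frac1{4r^2}q^2$, and then replace $h$ by $r$. The replacement costs at most
\[
C\int_1^\infty(r+R)^{-2}|\gamma|(1+r|\nabla_{t,r}\theta|)\,dr\lesssim R^{-3/2}.
\]
Up to this error, the last integral is bounded below by
\[
\frac d{dt}\int\zeta b_0q^2+\int\zeta\Big(-\p_tb_0-\p_rb_1-\frac{(1-\eta)B_r}{4r^3}\Big)q^2,
\]
where
\[
b_0=-\frac{(1-\eta)B_t}{2r^2}+\frac{\beta_t}{4r},\qquad b_1=\frac{(1-\eta)B_r}{2r^2}-\frac{\beta_r}{4r}.
\]
The expression in large parentheses equals
\[
\frac{3B-r^3B_{rrr}}{4r^4}+O\Big(\frac{(\eta+c^2)B}{r^4}\Big).
\]
Since $r^3B_{rrr}=24B^2(1-B)(2B-1)\le\frac4{\sqrt3}B$ and $\frac4{\sqrt3}<3$, it is nonnegative for small $\eta$ and $c$.

Now integrate in time, and let $R$ again denote the initial radius. By \eqref{q}, the terms $\int\mu Ae$, $\int\zeta b_0q^2$ and $\int\zeta v^2B_rq\theta_r$ are $O(c)$. The other errors contribute $O(c^{-1}R^{-1/2})$. During the first $R$ units of time, and for $r\le R$, we have $B_r\gtrsim r/R^2$ and $|Xz|^2\ge\frac12|z_r|^2-c^2|z_t|^2$. The lemma follows.
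\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Take $c=R^{-1/4}$ and $t_2-t_1\ge2R$. Apply Lemma \ref{mono} from $t_1$ to $(t_1+t_2)/2$. Apply it also to the time-reversed solution, from $t_2$ back to the same midpoint. The midpoint values cancel when we add, so
\[
\cP(t_2,R)-\cP(t_1,R)\ge c_0\cD(t_1,R)-CR^{-1/4}.
\]
Choose $t_n\to\infty$, with gaps at least $2R$, along which $\cD(t_n,R)$ tends to its upper limit and $\cP(t_n,R)$ converges. Apply the inequality to consecutive terms.
\end{proof}

\section{Phase analysis}\label{secphase}

Here we prove Proposition \ref{P2}. We work in $r\ge R_0$, where $R_0\geq1$ is chosen at the end. Constants do not depend on $R_0$. Put $\eps_1=\eps+R_0^{-1}$. By \eqref{flux} and \eqref{Uinf},
\begin{equation}\label{flux2}
\int_{{\rm ray}\cap\{r\ge R_0\}}r\big(\gamma^2+|\p_\pm\gamma|^2+|\p_\pm\theta|^2\big)\,dr\lesssim\eps_1^2 .
\end{equation}
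Identities along rays are used for almost every ray. By \eqref{q}, the functions $y_\pm=\sqrt r\,\theta\mp q/\sqrt r$ satisfy
\[
\p_\pm y_\pm=\frac{y_\mp}{2r}-\sqrt r\,\gamma\,\p_\pm\theta .
\]
Only the derivative tangent to the ray occurs on the right. Hence, by \eqref{flux2},
\[
Y_\pm(t,r)=\int_r^\infty(\sqrt{r'}\,\gamma\,\p_\pm\theta)(t\pm(r'-r),r')\,dr'
\]
converges, and $\cY:=\max_\pm\operatorname*{ess\,sup}_{t,\,r\ge R_0}\sqrt r\,|Y_\pm|$ is finite. Let $T_sg(t,r)=g(t+s,r)-g(t,r)$.

\begin{lemma}\label{ylem}
For a small non-radiative solution, $|T_sy_\pm|\lesssim\cY r^{-1/2}$ when $|s|\le1$ and $r\ge R_0$.
\end{lemma}

\begin{proof}
Put $Z_\pm=T_s(y_\pm-Y_\pm)$, so that
\begin{equation}\label{Z}
\p_\pm Z_\pm=\frac1{2r}(Z_\mp+T_sY_\mp).
\end{equation}
Write $\|Z(r)\|=\max_\pm\|Z_\pm(\cdot,r)\|_{L^\infty}$. Two points with the same $r$ are joined by an outgoing and an incoming segment. So \eqref{flux} and \eqref{q} give
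\begin{equation}\label{logg}
|\theta(t,r)-\theta(t',r)|\lesssim\log^{1/2}(1+|t-t'|/r),\qquad |T_sq|\lesssim\sqrt r .
\end{equation}
In particular $Z$ is bounded. Next, $\p_ty_\pm=\pm\sqrt r(\p_\pm\theta-(2+\gamma)\theta_r)$. By \eqref{flux2} and \eqref{NR}, for every fixed $C$,
\[
\frac1R\int_R^{2R}\int_{|t\mp r|\le C}|\p_ty_\pm|^2\,dt\,dr\to0 .
\]
Thus there are $r_j\to\infty$ such that $Z_\pm(t\pm r_j,r_j)\to0$ for almost every $t$.

\emph{High frequencies.} Let $\Pi$ be $\Pi_{>\lambda}$ or $\Pi_\lambda$. On its range, $\p_t^{-1}$ is convolution with an $L^1$ function of norm $O(\lambda^{-1})$. Set $\widehat Z_\pm=\Pi Z_\pm\mp\frac1{4r}\p_t^{-1}\Pi Z_\mp$. Using $\p_\pm=\p_\mp\pm2\p_t$, we obtain
\[
\p_\pm\widehat Z_\pm=\frac1{2r}\Pi T_sY_\mp\pm\frac1{8r^2}\p_t^{-1}\Pi\big(2Z_\mp-Z_\pm-T_sY_\pm\big).
\]
Integrate along rays up to $r_j$. The boundary terms tend to zero by dominated convergence. The terms containing $Z$ contribute at most $C(\lambda r)^{-1}\sup_{r'\ge r}\|\Pi Z(r')\|$, which can be absorbed if $\lambda r\ge C_0$ with $C_0$ large. Therefore
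\[
\|\Pi Z(r)\|\lesssim\int_r^\infty\|\Pi T_sY(r')\|\,\frac{dr'}{r'}\qquad(\lambda r\ge C_0).
\]
In this range we conclude that $\|\Pi_{>\lambda}Z(r)\|\lesssim\cY r^{-1/2}$ and $\|\Pi_\lambda Z(r)\|\lesssim\lambda\cY r^{-1/2}$.

\emph{Low frequencies.} Fix $r$, and let $\lambda=2^{-j}C_0/r$ with $j\ge1$. Apply $\Pi_\lambda$ to \eqref{Z} and use Gronwall's inequality from $2^jr$ down to $r$. This gives $\sqrt r\,\|\Pi_\lambda Z(r)\|\lesssim(1+j)\lambda\cY$, which is summable in $j$. Finally $\Pi_{\le\lambda}Z(\cdot,r)\to0$ as $\lambda\to0$, because $q$ and $Y$ are bounded in $t$ and $\theta$ obeys \eqref{logg}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Lemma \ref{ylem} gives $|T_s\theta|\lesssim\cY/r$ and $|T_sq|\lesssim\cY$. Integration by parts in time yields
\[
\Big|\p_r\int_t^{t+1}\theta\,dt'\Big|=\Big|\int_t^{t+1}h^{-1}\p_{t'}\big(q(t',r)-q(t,r)\big)\,dt'\Big|\lesssim\frac\cY r\Big(1+\int_t^{t+1}|\gamma_t|\,dt'\Big).
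\]
By the energy bound, the oscillation of $\theta$ on a unit square at distance $r$ is thus $O(\cY/r)$.

Cut the integral defining $Y_\pm$ into unit segments $I_j$. On each, subtract a value of $\theta$ and integrate by parts. By \eqref{flux2},
\[
|Y_\pm(t,r)|\lesssim\sum_{j\ge0}\frac{\cY}{r+j}\,\|\sqrt{r'}\,\gamma\|_{H^1(I_j)}\lesssim\eps_1\cY r^{-1/2}.
\]
For large $R_0$ and small $\eps$, this forces $\cY=0$. So $\theta$ equals a constant $\theta_0$ on $r\ge R_0$. Lemma \ref{side}, applied to $\sqrt r\im(e^{-i\theta_0}u)$, shows that $e^{-i\theta_0}u$ is real everywhere. It is positive for $r\ge1$ by \eqref{basic}.
\end{proof}

\section{Amplitude analysis}\label{secamp}

Let $u$ be small, non-radiative, real, and positive for $r\geq1$. Put $w=\sqrt r(u-U)$. Then $|w|\lesssim\eps\min(1,\sqrt r)$ and
\begin{equation}\label{weq}
w_{tt}+Hw=-\cN,\qquad \cN=\sum_{d=2}^Da_dw^d+O(r^{-D/2}|w|^{D+1})
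\end{equation}
for every $D$. Here $a_2=a$ and $a_d\in S^{(1-d)/2}$. Fix $M\ge3$ with $M(M-1)>|\nu|$, and define
\[
\delta=\sup_{t\in\R,\ r\ge1}r^{-M}|w(t,r)|\lesssim\eps .
\]
Let $W=\zeta w$, regarded as a function on $\R\times\R$.

\begin{proposition}\label{symbol}
For all $n\ge0$, $0<\lambda\le1$ and dyadic $\kappa\ge1$,
\begin{align}
|P_{>\lambda}W(t,r)|&\lesssim_n\delta\lambda^{-M}\lr{\lambda r}^{-n},\label{sym1}\\
|P_\kappa W(t,r)|&\lesssim\delta\kappa^{-1/12}r^M\qquad(r\ge4).\label{sym2}
\end{align}
\end{proposition}

The proof combines Shatah's normal form \cite{Sh} with Duhamel's formula from $t=+\infty$ for outgoing waves and from $t=-\infty$ for incoming waves. The latter device is due to Tao \cite{T}.

\subsection{The normal form}
In this section, multiply $V$ and the $a_d$ by $\zeta(r/3)$, keeping their names. For any $L$, if $D$ is large enough,
\begin{equation}\label{N}
N:=W_{tt}+\Lambda^2W=-VW-\sum_{d=2}^Da_dW^d+N_0+\p_rN_1,
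\end{equation}
where $|N_0|\lesssim\delta\lr r^{-L}$, and $N_1=-2\zeta'w=O(\delta)$ is supported in $[1,2]$.

Let $J=(m+\p_r)^{-1}$, which is convolution with $e^{-mr}\mathbf 1_{r>0}$. Put $W_*=JW_t$ and $\vec W=(W,W_*)$. This pair is supported in $r\ge1$, and
\[
(\p_t+\p_r+m)(W_*-W)=-2mW+JN=O(\delta\lr r^M).
\]
Integrating along outgoing rays, and using the energy bound, we get
\begin{equation}\label{Wb}
|\vec W|\lesssim\delta\lr r^M,\qquad \|\vec W(t)\|_{H^1}\lesssim\eps,\qquad W_t=(m+\p_r)W_* .
\end{equation}
Define
\begin{gather*}
\cB(F_1,F_2)=-2m^2\cK(F_1,F_2)+4\p_r\cK(\p_rF_1,F_2),\\
Q=m^2\cK(W,W)+2\cK(W_r,W_r)+2\cK(W_t,W_t),\qquad Q_1=\cB(W,W_t).
\end{gather*}
Substituting $W_{tt}=-\Lambda^2W+N$ gives
\[
\p_tQ=Q_1+4\cK(W_t,N),\qquad \p_tQ_1=-\Lambda^2Q+W^2+\cB(W,N).
\]
To check the second identity, put $\xi=\xi_1+\xi_2$. The symmetric part of $2m^2+4\xi_1\xi$ is $2(m^2+\xi^2)$. That of $(2m^2+4\xi_1\xi)(m^2+\xi_2^2)$ is $\mathfrak d-(m^2+\xi^2)(m^2-2\xi_1\xi_2)$.

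The new unknowns $\widetilde W=W+aQ$ and $\widetilde W_1=W_t+aQ_1$ satisfy
\begin{gather}
\p_t\widetilde W=\widetilde W_1+\cS_1,\qquad \p_t\widetilde W_1=-\Lambda^2\widetilde W+\cS_2,\label{nf}\\
\cS_1=4a\cK(W_t,N),\qquad \cS_2=N+aW^2+a\cB(W,N)-2a'Q_r-a''Q .\notag
\end{gather}
The term $aW^2$ cancels against \eqref{N}. With $\Xi=\widetilde W+i\Lambda^{-1}\widetilde W_1$ and $\cS=\cS_1+i\Lambda^{-1}\cS_2$, we have $\p_t\Xi=-i\Lambda\Xi+\cS$.

\subsection{Estimates for the source}
For real $n\ge0$ set
\[
A_n=\delta+\sup_{t\in\R,\ 0<\lambda\le1}\lambda^M\|\lr{\lambda r}^nP_{>\lambda}\vec W(t)\|_{L^\infty}.
\]
By \eqref{Wb}, $A_0<\infty$.

\begin{lemma}\label{source}
Suppose $A_n<\infty$ and $0<\lambda\le1$. Then $\cS=\cS^{\rm lo}+\cS^{\rm hi}+i\Lambda^{-1}\p_rN_1$, where $\cS^{\rm lo}$ has Fourier support in $|\xi|\le\lambda/2$ and
\begin{equation}\label{S1}
\|\cS^{\rm hi}(t)\|_{11/12,p,g}\lesssim_n\lambda^{1-M}A_n,\qquad g=\lr{\lambda r}^{n+11/12},\quad1\le p\le2 .
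\end{equation}
Moreover,
\begin{gather}
|P_{>\lambda}(aQ)|+|P_{>\lambda}J(aQ_1)|\lesssim_n\lambda^{-M}\lr{\lambda r}^{-n-1/2}A_n,\label{S2}\\
\|aQ\|_{5/12,\infty,g_0}+\|J(aQ_1)\|_{5/12,\infty,g_0}\lesssim\eps\delta,\qquad g_0=\lr r^{1/2-M}.\label{S3}
\end{gather}
Finally, for fixed $\phi\in C_c^\infty(0,\infty)$ and $R\ge1$,
\begin{equation}\label{S4}
\Big|\int\cS_1\phi(r/R)\,dr\Big|+\Big|\int(\cS_2+VW)\phi(r/R)\,dr\Big|\lesssim\delta(\eps R^{M-1}+1).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{bil}, the terms containing $N_0$ contribute $O(\delta)$ to \eqref{S1} and \eqref{S4}. The same holds for the bilinear terms containing $\p_rN_1$, because $a$ and $N_1$ have separated supports and $\mathsf k$ is smooth and exponentially decaying away from $0$.

Apart from $\p_rN_1$ itself, each remaining term is multilinear in $d$ components of $\vec W$ and one or two coefficients. The orders of the coefficients add up to at most $-s$, where
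\[
s=2\ \text{ if }d=1,\qquad s=\tfrac32\ \text{ if }d=2,\qquad s=1\ \text{ if }d\ge3 .
\]
Lemma \ref{bil} lets us measure \emph{any one} of the fields in a weighted $L^\infty$ norm and the others in $H^1$. Indeed, in $\cK(\nabla W,N)$ we put the derivative on the kernel, using $W_t=(m+\p_r)W_*$ when needed. In $\cK(\nabla W,\nabla W)$ we do this for the chosen field and estimate the other derivative in $L^2$. An outer derivative occurs only in $\cS_2$, where it is compensated by $\Lambda^{-1}$. The fields not chosen supply $O(\eps)$ in $L^2$ if $d=2$, and $O(\eps^2)$ in $L^1\cap L^2$ if $d\ge3$. Using $|\vec W|\lesssim\delta\lr r^M$ for the chosen field gives \eqref{S4}. The same argument and Bernstein's inequality give \eqref{S3}.

For \eqref{S1}, put $\varrho=\lambda^{-1}\lr{\lambda r}\ge\lr r$ and $\lambda'=\lambda/(4D+12)$. Split each coefficient $b\in S^{-s'}$ as $b^{\rm lo}+b^{\rm hi}$, with $b^{\rm lo}=P_{\le\lambda'}(\zeta(\lambda r)b)$. Taylor's formula and the vanishing moments of the kernel give
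\[
|\p^jb^{\rm lo}|\lesssim\varrho^{-s'},\qquad |\p^jb^{\rm hi}|\lesssim\lr r^{-s'}\lr{\lambda r}^{-L}.
\]
When all coefficients are low, split each field by $P_{\le\lambda'}+P_{>\lambda'}$ as well. The terms with all factors low form $\cS^{\rm lo}$.

If the coefficients are low and some field is high, choose that field. Together with the coefficients it supplies the factor
\begin{equation}\label{factor}
\varrho^{-s}\lambda^{-M}\lr{\lambda r}^{-n}A_n .
\end{equation}
If some coefficient is high, choose any field. We then get $\delta\lr r^{M-s}\lr{\lambda r}^{-L}$, which is also bounded by a multiple of \eqref{factor}, since $M\ge s$.

Now $\varrho^{-s}\lr{\lambda r}^{11/12}$ has norm $O(\lambda)$ in $L^1\cap L^2$ if $s=2$, in $L^2\cap L^\infty$ if $s=\frac32$, and in $L^\infty$ if $s=1$. H\"older's inequality gives \eqref{S1}. The same splitting applied to $aQ$ and $J(aQ_1)$ bounds their high parts pointwise by \eqref{factor} with $s=\frac12$. This proves \eqref{S2}.
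\end{proof}

\subsection{Proof of Proposition \ref{symbol}}
We claim that
\begin{equation}\label{gain}
A_{n+1/12}\lesssim_nA_n .
\end{equation}
By time translation, take $t=0$. For $r\le4/\lambda$, the bound \eqref{Wb} and the support of $\vec W$ give $|P_{>\lambda}\vec W|\lesssim\delta\lambda^{-M}\lr{\lambda r}^{-L}$. So let $r\ge4/\lambda$.

By \eqref{S2} it suffices to estimate $P_\kappa\Xi$ and $J\Lambda P_\kappa\Xi$, and to sum over $\kappa=2^j\lambda$, $j\ge0$. The symbol of $J\Lambda$ can be absorbed in $\phi_\kappa$ in \eqref{KG}, so we omit it. We treat the positive-frequency part $P_\kappa^+$; negative frequencies are handled in the same way with negative times. Duhamel's formula reads
\begin{equation}\label{duh}
P_\kappa^+\Xi(0,r)=\big[e^{iT\Lambda}P_\kappa^+\Xi(T)\big](r)-\int_0^T\big[e^{it\Lambda}P_\kappa^+\cS(t)\big](r)\,dt .
\end{equation}

\emph{The boundary term.} Fix $r$ and $\kappa$, and average \eqref{duh} over $R\le T\le2R$ with a smooth density at scale $R$. We show that the first term on the right tends to zero as $R\to\infty$. Its kernel is bounded in $L^2$ and is $o(1)$ in $L^2$ outside $v_\kappa T/2\le r'\le2T$. The normal form corrections contribute $o(1)$, because $a\to0$ and $Q,JQ_1$ are bounded in $L^2$. In the term containing $W_t$, integrate by parts in $T$. Up to $O(1/R)$ this gives a term containing $W$, with a kernel of the same type. Such a kernel is the derivative of another one, since its frequencies are bounded away from zero. It remains to observe that $w_r=\sqrt\mu\,z_r+O(|w|/r)$, so \eqref{NR} gives
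\[
\frac1R\int_R^{2R}\|W_r(T)\|^2_{L^2(v_\kappa T/2,\,2T)}\,dT\to0 .
\]

\emph{The integral.} The part $\cS^{\rm lo}$ does not contribute. The region $r'\le(r+v_\kappa t)/2$ contains the support of $N_1$. There we use the last bound in \eqref{KG}, the case $p=1$ of \eqref{S1}, and $v_\kappa\gtrsim\lambda$. The contribution is $O(\lambda^{-M}(\kappa r)^{-L}A_n)$.

In the other region $g(r')\gtrsim(\lambda(r+v_\kappa t))^{n+11/12}$. If $\lambda\le\kappa\le1$, then $P_\kappa$ is uniformly bounded on $L^1(g\,dr)$. So \eqref{KG} and \eqref{S1} bound the contribution by
\[
\lambda^{1-M}A_n\int_0^\infty\frac{t^{-1/2}\,dt}{(\lambda(r+v_\kappa t))^{n+11/12}}\lesssim\Big(\frac\lambda\kappa\Big)^{1/2}\lambda^{-M}(\lambda r)^{-n-5/12}A_n .
\]
If $\kappa\ge1$, interpolation in \eqref{KG} gives $\|K(t)\|_{L^3}\lesssim\kappa^{5/6}t^{-1/6}$. With $p=3/2$ in \eqref{S1}, the contribution is bounded by
\[
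\kappa^{-1/12}\lambda^{1-M}A_n\int_0^\infty\frac{t^{-1/6}\,dt}{(\lambda(r+t))^{n+11/12}}\lesssim\kappa^{-1/12}\lambda^{-M}(\lambda r)^{-n-1/12}A_n .
\]
Summing over $\kappa$ proves \eqref{gain}.

By \eqref{gain}, every $A_n$ is finite. Also $|P_{>\lambda}\vec W|\lesssim\delta\lambda^{-M}\lr{\lambda r}^M$ by \eqref{Wb}. Separating $\lr{\lambda r}\le C_1$ from its complement, we get
\[
A_n\le CC_1^{n+M}\delta+C_1^{-1/12}A_{n+1/12}.
\]
For large $C_1$, \eqref{gain} lets us absorb the last term. So $A_n\lesssim_n\delta$, which proves \eqref{sym1}. The estimates above with $\lambda=1$, together with \eqref{S3}, prove \eqref{sym2}. \qed

\section{Rigidity}\label{secrig}

Suppose Proposition \ref{P3} fails. Then there are nonzero solutions $w_j$ as in Section \ref{secamp}, with $\eps_j\to0$. Lemma \ref{side} shows that $\delta_j>0$ and
\begin{equation}\label{wj}
|w_j|\lesssim\delta_j(r^{-1/2}+r^M).
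\end{equation}
After time translations, there are $r_j\ge1$ with $|w_j(0,r_j)|\ge\frac12\delta_jr_j^M$. We often omit the index $j$.

\subsection{A nonzero linear limit}

\begin{lemma}\label{bounded}
The sequence $r_j$ is bounded.
\end{lemma}

\begin{proof}
Suppose $R=r_j\to\infty$. By \eqref{Wb}, along a subsequence,
\[
\delta^{-1}R^{-M}e^{imR^2s}(W+iW_*)(R^2s,Ry)
\]
converges locally weak-$*$ on $\R\times(0,\infty)$ to a function $\Psi(s,y)$ with $|\Psi|\lesssim y^M$. For real $\phi\in C_c^\infty(0,\infty)$ set
\[
c_j(s,\phi)=\frac{e^{imR^2s}}{\delta R^{M+1}}\int\Big(\widetilde W+\frac im\widetilde W_1\Big)(R^2s,r)\,\phi(r/R)\,dr .
\]
By \eqref{Wb} and \eqref{S3}, these functions are bounded and converge weakly to $\int\Psi\phi\,dy$. Let $\mathcal L=\p_y^2+\nu y^{-2}$. By \eqref{nf}, \eqref{S3}, \eqref{S4} and \eqref{H},
\[
\p_sc_j(s,\phi)=\frac i{2m}\Big(c_j(s,\mathcal L\phi)+e^{2imR^2s}\,\overline{c_j(s,\mathcal L\phi)}\Big)+o(1),
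\]
uniformly in $s$. Hence each $c_j(\cdot,\phi)$ is uniformly Lipschitz and converges locally uniformly. The oscillating term tends weakly to zero, so $2m\p_s\Psi=i\mathcal L\Psi$.

We show that $\Psi=0$. Let $\Psi_\lambda=\chi(-i\p_s/\lambda)\Psi$. By Bernstein's inequality,
\[
\|\p_y^2\Psi_\lambda\|_{L_s^\infty}\le(|\nu|y^{-2}+C\lambda)\|\Psi_\lambda\|_{L_s^\infty}.
\]
Integrate twice from $y=0$. The finite number $n_0=\sup_{y<y_0}y^{-M}\|\Psi_\lambda\|_{L_s^\infty}$ satisfies
\[
n_0\le\frac{|\nu|+C\lambda y_0^2}{M(M-1)}\,n_0 .
\]
By the choice of $M$, it vanishes for small $y_0$. Gronwall's inequality then gives $\Psi_\lambda=0$ for all $y$. Thus $\Psi=0$, and $c_j(0,\phi)\to0$ for every $\phi$.

On the other hand, \eqref{sym1} gives $|P_{>C_1/R}W(0,R)|\le\frac14\delta R^M$ for a large fixed $C_1$. So $|P_{\le C_1/R}W(0,R)|\ge\frac14\delta R^M$. This says that
\[
\Big|\int W(0,r)\phi_0(r/R)\,dr\Big|\ge\frac14\delta R^{M+1}
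\]
for a fixed real Schwartz function $\phi_0$. Approximating $\phi_0$ in $L^1((0,\infty),y^Mdy)$ by $\phi\in C_c^\infty(0,\infty)$ gives a contradiction.
\end{proof}

By \eqref{Wb}, for each $\kappa$ the functions $P_{\le\kappa}W_j/\delta_j$ are locally uniformly Lipschitz in $(t,r)$. By \eqref{sym2}, the functions $w_j/\delta_j$ are therefore equicontinuous on compact subsets of $\{r\ge4\}$. Formula \eqref{diamond} with $R=4$, and \eqref{wj}, extend this to $\{r>0\}$. Along a subsequence,
\[
w_j/\delta_j\to w_\infty\quad\text{locally uniformly},\qquad(\p_t^2+H)w_\infty=0 .
\]
The limit is real and bounded in $t$ for each $r$. It is nonzero by Lemma \ref{bounded}.

\subsection{Green's identity}
Let $\phi\in C_c^\infty(\R)$, and let $\Theta(r,\tau)$ solve $H\Theta=\tau^2\Theta$ and depend smoothly on $\tau$ near $\operatorname{supp}\phi$. Define
\[
\varphi(t,r)=\int e^{-i\tau t}\phi(\tau)\Theta(r,\tau)\,d\tau,\qquad I(r)=\int(\varphi w_r-\varphi_rw)\,dt .
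\]
By \eqref{weq}, $I'=\int\varphi\cN\,dt$. In particular $I$ is $C^1$.

\begin{lemma}\label{green}
\textup{(i)} If $\Theta=\psi$, then $I(r_0)=\iint_{r<r_0}\varphi\cN=O(\delta^2)$ for each fixed $r_0>0$.

\textup{(ii)} If $\operatorname{supp}\phi$ is disjoint from $\Omega\cup-\Omega$, then $I(r_0)=O(\delta^2)$ for every $\Theta$.

\textup{(iii)} If $\Theta=\psi$ and $\operatorname{supp}\phi\subset(m,\infty)$, then
\[
\lim_{R\to\infty}\iint\chi(r/R)\,\varphi\,a\,w_\infty^2\,dt\,dr=0.
\]
\end{lemma}

\begin{proof}
(i) For $r\le1$ we have $|\varphi|+r|\varphi_r|\lesssim r^{3/2}\lr t^{-2}$. Since $|w|\lesssim\sqrt r$, integration by parts shows that smooth averages of $I$ over $[r,2r]$ tend to zero as $r\to0$. Also $|\cN|\lesssim r^{-1/2}w^2$, so \eqref{wj} gives
\begin{equation}\label{dom}
|\varphi\cN|\lesssim\delta^2\lr t^{-2}\qquad(r\le r_0).
\end{equation}
This proves (i).

Next suppose $\operatorname{supp}\phi\subset\{|\tau|>m\}$. Let $\chi_R$ be a smooth bump at scale $R$ supported in $r\approx R$, with $R$ large. We claim that, for $b\in S^0$ and $d\ge1$,
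\begin{equation}\label{osc}
\Big|\iint\chi_Rb\,\varphi\,w^d\Big|+\Big|\iint\chi_Rb\,\varphi_r\,w^d\Big|\lesssim\delta^dR^{-1}.
\end{equation}
The two terms are treated alike. Express $\Theta$ through $\psi_\pm$, and fix $\lambda\le1$ with $8d\lambda<k(\tau)$ on $\operatorname{supp}\phi$. Lemma \ref{jost} and integration by parts in $\tau$ and $r$ give
\[
|\chi_R\varphi|\lesssim\lr{t/R}^{-2},\qquad|P_{\le2d\lambda}(\chi_Rb\varphi)|\lesssim R^{-L}\lr{t/R}^{-2}\lr{r/R}^{-L}.
\]
The second bound controls the contribution of $(P_{\le\lambda}W)^d$, which is $O(\delta^d\lr r^{dM})$ and has frequencies at most $2d\lambda$. The first controls that of $W^d-(P_{\le\lambda}W)^d$, which is $O(\delta^dR^{-L})$ on $r\approx R$ by \eqref{sym1}. This proves \eqref{osc}.

The case $d=1$ shows that smooth averages of $I$ over $r\approx R$ tend to zero. Taking $D$ large in \eqref{weq}, we also get $\iint\chi_R\varphi\cN=O(\delta^2R^{-1})$. Summing over dyadic $R$,
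\begin{equation}\label{far}
I(r_0)=-\lim_{R\to\infty}\iint_{r>r_0}\chi(r/R)\varphi\cN=O(\delta^2).
\end{equation}
If instead $\operatorname{supp}\phi\subset(-m,m)$ and $\Theta=\psi_+$, then \eqref{far} holds by exponential decay. When $|\tau|<m$ and $\tau^2$ is not an eigenvalue, $\psi$ and $\psi_+$ form a basis of solutions. Together with (i), this proves (ii).

In the setting of (iii), part (i) and \eqref{far} give $\lim_{R\to\infty}\iint\chi(r/R)\varphi\cN=0$. Divide by $\delta_j^2$. The dyadic tails are uniformly summable. On bounded $r$-intervals $\cN/\delta_j^2\to aw_\infty^2$ pointwise, and \eqref{dom} allows dominated convergence. This proves (iii).
\end{proof}

\subsection{Proof of Proposition \ref{P3}}
In Lemma \ref{green}(ii) choose $\Theta(r_0,\tau)=0$ and $\p_r\Theta(r_0,\tau)=1$. Dividing by $\delta_j$, we see that the temporal Fourier transform of $w_\infty(\cdot,r_0)$ is supported in $\Omega\cup-\Omega$.

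Let $\Sigma$ be the closure of the union of these supports over $r_0>0$. It is nonempty and symmetric. Its smallest positive element $\omega$ is isolated in $\Sigma$: either $\omega^2$ is an isolated eigenvalue, or $\Sigma=\{\pm m\}$. Since $w_\infty$ is bounded in time, its component at frequency $\omega$ is $c(r)e^{i\omega t}$, with $c\not\equiv0$ and $Hc=\omega^2c$. By Lemma \ref{green}(i), the Wronskian of $c$ and $\psi(\cdot,\omega)$ vanishes. So $c=c_0\psi(\cdot,\omega)$ with $c_0\ne0$.

A sum of two positive elements of $\Sigma$, not both $\omega$, exceeds $2\omega$ by a fixed amount. A sum of elements of opposite signs is at most $m$, and $m<2\omega$ by Assumption \ref{A}(a). Thus the only component of $w_\infty^2$ near frequency $2\omega$ is $c_0^2\psi(r,\omega)^2e^{2i\omega t}$. Apply Lemma \ref{green}(iii) with $\phi$ supported near $2\omega$ and $\phi(2\omega)=1$. It gives $2\pi c_0^2\Gamma(\omega)=0$, contrary to \eqref{FGR}. \qed

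\section{The spectral conditions}\label{secgen}

We prove Theorem \ref{generic}. In this section $f(u)=u^3-u$. The profile $U$ is then real analytic, with $U'>0$ \cite{CEQ}, and $U'\sim r^{-3}$ by \eqref{Uinf}.

\subsection{The lowest eigenvalue}
The function $U_-=r/\sqrt{r^2+4}$ satisfies
\[
-\frac{\Delta_1U_-}{U_-}=\frac{r^2+16}{(r^2+4)^2}\le1-U_-^2 .
\]
So $z=U_-/U$ is smooth and even, tends to $1$, and obeys $\mu^{-1}(\mu z')'\ge U^2(z^2-1)z$. The maximum principle gives $U\ge U_-$.

On $L^2(r\,dr)$ we have $-\Delta_1\ge r^{-2}$. We also have $-\Delta_1-1+U^2\ge0$, because this operator annihilates the positive function $U$. Combining the two inequalities with weights $\frac23$ and $\frac13$,
\[
-\Delta_1-1+3U^2\ge\frac23(r^{-2}-1)+\frac83U_-^2=\frac12+\frac{(3r^2-4)^2}{6r^2(r^2+4)} .
\]
Hence the lowest eigenvalue of $H$ exceeds $\frac12=m^2/4$. This persists for $f_s$ with $s$ small.

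\subsection{Genericity of the golden rule}
Write $U_s=U+s\eta$. By \eqref{fs},
\begin{equation}\label{bs}
b_s:=f_s'(U_s)=\frac{(\Delta_1U_s)'}{U_s'},\qquad a_s=\frac{b_s'}{2\sqrt r\,U_s'} .
\end{equation}
These coefficients are analytic in $s$, and independent of $s$ outside $\operatorname{supp}\eta$. For each small $s$ there are infinitely many eigenvalues $\omega_j(s)^2<m^2$, all simple and isolated. They are therefore analytic in $s$ on a common real interval. Put $\omega_\infty=m$. Outside $\operatorname{supp}\eta$, the functions in \eqref{FGR} are combinations of unperturbed solutions, with analytic coefficients. So $\Gamma_j(s):=\Gamma(\omega_j(s))$ is real analytic for each $j\le\infty$. A dot denotes $\p_s$ at $s=0$.

\begin{lemma}\label{var}
If $\Gamma_j(0)=0$, then $\dot\Gamma_j=\int\mathcal E_j\eta\,dr$ for all $\eta\in C_c^\infty(0,\infty)$, where $\mathcal E_j$ is real analytic and not identically zero.
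\end{lemma}

\begin{proof}
Write $\omega=\omega_j$ and $\psi_l=\psi(\cdot,l\omega)$ for $l=1,2$. If $\omega=m$, all solutions of $H\psi=m^2\psi$ lie in $S^{1/2}$, and $\psi_1=C\sqrt r\,(\cos(\sqrt2\log r+c)+o(1))$ with $C\neq0$. In that case we let $R\to\infty$ only through values where $|\psi_1(R)|\gtrsim\sqrt R$. We first show that
\begin{equation}\label{dG}
\dot\Gamma_j=\int\dot a\,\psi_1^2\psi_2+\int\dot b\,Z,\qquad|Z|\lesssim R^{1/2}\psi_1(R)^2\ \text{ on }[R,R+1],
\end{equation}
with $Z$ real analytic and independent of $\eta$.

Let $g_l(r,r')$ solve $Hg_l=(l\omega)^2g_l$ in $r$, with $g_l=0$ and $\p_rg_l=1$ at $r=r'$. Variation of constants gives
\[
\int a\psi_1^2\dot\psi_2=\int\dot b\,(X\psi_2+c_1\psi_1^2),\qquad X(r')=\int_{r'}^\infty g_2(r,r')\,a\psi_1^2\,dr .
\]
The constant $c_1$ comes from $\p_s\omega^2=\int\dot b\psi_1^2/\int\psi_1^2$, and is absent if $\omega=m$. Integrals at infinity are understood as in \eqref{FGR}.

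Similarly $2\int a\psi_1\psi_2\dot\psi_1=\int\dot b\,Y\psi_1$. If $\omega=m$, take $Y(r')=2\int_{r'}^\infty g_1(r,r')\,a\psi_1\psi_2\,dr$. Integration by parts then gives $X=O(r^{1/2})$ and $Y=O(r)$. If $\omega<m$, take the solution $Y\in L^2$, $Y\perp\psi_1$, of $(H-\omega^2)Y=-2a\psi_1\psi_2$. It exists because $\Gamma_j(0)=0$. From $(\psi_1^2(Y/\psi_1)')'=2a\psi_1^2\psi_2$ we get $Y=O(r^{1/2}|\psi_1|)$ at infinity, while $X=O(\psi_1^2)$. In both cases $X$ and $Y$ solve equations with analytic coefficients. This proves \eqref{dG}. By \eqref{bs} and integration by parts, $\dot\Gamma_j$ has an analytic density $\mathcal E_j$.

Now take $\eta=U'(r)\xi(r-R)$, with $\xi$ in a bounded subset of $C_c^\infty(0,1)$. By \eqref{bs} and \eqref{Uinf},
\[
\dot b=\xi'''-m^2\xi'+O(R^{-1}),\qquad\dot a=\tfrac12R^{5/2}\big(\xi''''-m^2\xi''+O(R^{-1})\big).
\]
Put $\alpha=i(2k(\omega)+k(2\omega))$. By Lemma \ref{jost} and \eqref{dG}, for some $C_2\ne0$,
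\[
\dot\Gamma_j=R^{5/2}\psi_1(R)^2\Big\{\re\Big[C_2e^{ik(2\omega)R}(\alpha^4-m^2\alpha^2)\int\xi(y)e^{\alpha y}\,dy\Big]+o(1)\Big\}.
\]
Since $\im\alpha\ne0$, we have $\alpha^4-m^2\alpha^2\ne0$. For the same reason, $\int\xi e^{\alpha y}\,dy$ takes every value of modulus one as $\xi$ ranges over a suitable bounded set of real functions. So $\dot\Gamma_j\ne0$ for some $\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{generic}}
Part (a) of Assumption \ref{A} was verified above. If $\Gamma_j(0)=0$, then by Lemma \ref{var} and analyticity $\mathcal E_j$ does not vanish identically on $[1,2]$. So $\dot\Gamma_j=0$ defines a closed hyperplane in $\mathcal X$. The complement of these countably many hyperplanes is residual. For $\eta$ in this complement, none of the analytic functions $\Gamma_j(s)$, $j\le\infty$, vanishes identically. The union of their zero sets is countable, and outside it \eqref{FGR} holds. \qed

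\begin{thebibliography}{99}
\bibitem{BC} D. Bambusi and S. Cuccagna, \emph{On dispersion of small energy solutions to the nonlinear Klein Gordon equation with a potential}, Amer. J. Math. 133 (2011).
\bibitem{BJQU} J. J. Blanco-Pillado, D. Jim\'enez-Aguilar, J. M. Queiruga and J. Urrestilla, \emph{Internal excitations of global vortices}, arXiv:2107.02215.
\bibitem{CEQ} X. Chen, C. M. Elliott and T. Qi, \emph{Shooting method for vortex solutions of a complex-valued Ginzburg--Landau equation}, Proc. Roy. Soc. Edinburgh Sect. A 124 (1994).
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).
\bibitem{Gr} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990).
\bibitem{GPS} P. Gravejat, E. Pacherie and D. Smets, \emph{On the stability of the Ginzburg--Landau vortex}, Proc. Lond. Math. Soc. 125 (2022).
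\bibitem{INSZ} R. Ignat, L. Nguyen, V. Slastikov and A. Zarnescu, \emph{Uniqueness results for an ODE related to a generalized Ginzburg--Landau model for liquid crystals}, SIAM J. Math. Anal. 46 (2014).
\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. 30 (2017).
\bibitem{LM} L. Lassoued and P. Mironescu, \emph{Ginzburg--Landau type energy with discontinuous constraint}, J. Anal. Math. 77 (1999).
\bibitem{LP} T. L\'eger and F. Pusateri, \emph{Internal modes and radiation damping for quadratic Klein--Gordon in 3D}, arXiv:2112.13163.
\bibitem{LLY} Z. Lei, J. Liu and Z. Yang, \emph{Energy transfer and radiation in Hamiltonian nonlinear Klein--Gordon equations: general case}, arXiv:2307.16191.
\bibitem{LS} B. Liu and A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, arXiv:2501.07732.
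\bibitem{LPPSS} J. L\"uhrmann, J. M. Palacios, F. Pusateri, W. Schlag and S. Shahshahani, \emph{Asymptotic stability of the degree-one vortex in the abelian Yang--Mills--Higgs model}, arXiv:2608.10610, with companion papers arXiv:2608.10608 and arXiv:2608.10609.
\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001).
\bibitem{Mo} C. S. Morawetz, \emph{Time decay for the nonlinear Klein--Gordon equation}, Proc. Roy. Soc. London Ser. A 306 (1968).
\bibitem{PP} J. M. Palacios and F. Pusateri, \emph{Linearized dynamic stability for vortices of Ginzburg--Landau evolutions}, arXiv:2409.04393.
\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{Si} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).
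\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).
\bibitem{T} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. 1 (2004).
\bibitem{WX} M. I. Weinstein and J. Xin, \emph{Dynamic stability of vortex solutions of Ginzburg--Landau and nonlinear Schr\"odinger equations}, Comm. Math. Phys. 180 (1996).
\end{thebibliography}
\end{document}
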